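\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Rinv}{\mathcal R^{\mathrm{inv}}}
\newcommand{\Ainv}{\mathcal A^{\mathrm{inv}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\bK}{\mathbf K}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Complete metrics with invertible Dirac operator]{The homotopy type of spaces of complete metrics with invertible Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak homotopy type of the space of complete metrics with invertible Dirac operator on every connected spin manifold of dimension $n\geq3$, compact or not. If the space is nonempty, this type depends only on $n$ modulo $8$ and on the number of ends. This removes both the compactness and the cobordism from a theorem of Gro\ss e and Pederzani. Within a quasi-isometry class of bounded coarse geometry or finite asymptotic dimension, the space is a real $K$-theory space of the Roe algebra as soon as the coarse index vanishes. For arbitrary quasi-isometry classes this is false.
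\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a connected spin manifold without boundary of dimension $n\geq3$, not necessarily compact. The Dirac operator $D^g$ of a complete metric $g$ is essentially self-adjoint. It is \emph{invertible} if zero is not in its $L^2$-spectrum, as happens whenever the scalar curvature is uniformly positive. We ask how much of the topology of the space $\Rinv(M)$ of such metrics is seen by index theory.\medskip

For closed $M$ the index $\alpha(M)\in KO_n(\RR)$ vanishes if $\Rinv(M)\neq\emptyset$. Ammann, Dahl and Humbert \cite{ADH} proved the converse by surgery. Gro\ss e and Pederzani developed their construction for families, on the model of the work of Chernysh and Walsh \cite{Ch,Wa} on positive scalar curvature.

\begin{theorem*}\cite{GP}
Spin cobordant closed connected nonempty spin manifolds $M$, $\widetilde M$ of dimension $n\geq3$ satisfy $\Rinv(M)\simeq\Rinv(\widetilde M)$.
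\end{theorem*}

The later papers \cite{AD,Lo} treat its proof as not yet complete, and we will not use it. Further information on the closed case comes from Hitchin's index difference $\pi_k\Rinv(M)\to KO_{n+k+1}(\RR)$ \cite{Hit}, which is known to be nontrivial in many cases \cite{Da,BERW,CSS}. Ammann and Dahl \cite{AD} proved connectedness in dimensions $2$ and $4$. Lockman \cite{Lo} showed that cobordism invariance fails for surfaces. On open manifolds there are existence results for cylindrical and for periodic ends \cite{Da,DG,RS}, while coarse index theory provides obstructions and secondary invariants \cite{Roe,HR,Ze}.\medskip

We treat all manifolds at once. Let $\mathcal R_k$ be the set of complete metrics whose Dirac operator has no spectrum in $(-\frac1k,\frac1k)$, with the compact-open $C^\infty$-topology. We give $\Rinv(M)=\bigcup_k\mathcal R_k$ the colimit topology. Thus compact families have a uniform spectral gap, as index theory requires. For closed $M$ this is the usual topology. For open $M$ the plain compact-open topology carries no homotopical information, see Proposition~\ref{prop:co}.

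For a real $C^*$-algebra $B$ let $\bK_m(B)$ be the $K$-theory space with $\pi_k\bK_m(B)=KO_{m+k}(B)$. Let $\mathrm e(M)\in\{0,1,\dots,\infty\}$ be the number of ends of $M$.

\begin{theorem}\label{thm:ends}
Let $M$ be a connected spin manifold of dimension $n\geq3$.
\begin{enumerate}[(i)]
\item If $M$ is noncompact, then $\Rinv(M)\neq\emptyset$ if and only if $\alpha(N)=0$ for every closed hypersurface $N$ that bounds a possibly noncompact domain in $M$. In this case $\Rinv(M)$ is weakly equivalent to
\[\bK_n(\RR)^{\mathrm e(M)-1},\]
where the product is countably infinite if $\mathrm e(M)=\infty$.
\item If $M$ is closed, then $\Rinv(M)\neq\emptyset$ if and only if $\alpha(M)=0$. In this case $\Rinv(M)$ is weakly equivalent to $\bK_{n+1}(\RR)$.
\end{enumerate}
\end{theorem}

Hence two nonempty spaces $\Rinv(M)$ and $\Rinv(\widetilde M)$ are weakly equivalent whenever the dimensions agree modulo $8$ and $\mathrm e(M)=\mathrm e(\widetilde M)$. For closed manifolds these spaces are open in Fr\'echet spaces and so have the homotopy type of CW complexes. Since $\alpha$ is a cobordism invariant, this contains the theorem of \cite{GP}. For every manifold with one end, $\Rinv(M)$ is nonempty and weakly contractible.\medskip

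One can also prescribe the large scale geometry. Call a complete metric $g_0$ \emph{finitely colourable} if for every $R>0$ there is a cover of $M$ by sets of uniformly bounded diameter, coloured with finitely many colours, in which distinct sets of the same colour have distance more than $R$. The number of colours may depend on $R$. This holds if the asymptotic dimension is finite. It also holds for bounded coarse geometry, and so whenever the Ricci curvature is bounded below. Let $\Rinv(M,g_0)$ be the colimit of the spaces
\[\{g\in\mathcal R_k\mid k^{-1}d_{g_0}-k\leq d_g\leq kd_{g_0}+k\},\]
and let $C^*(M,g_0)$ be the real Roe algebra.

\begin{theorem}\label{thm:qi}
Let $M$ be as above and let $g_0$ be finitely colourable. Then $\Rinv(M,g_0)$ is nonempty if and only if the coarse index $\ind D^{g_0}\in KO_n(C^*(M,g_0))$ vanishes. In this case the index difference is a weak equivalence
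\[\Rinv(M,g_0)\simeq\bK_{n+1}(C^*(M,g_0)).\]
\end{theorem}

In particular, the weak homotopy type is then a quasi-isometry invariant in each dimension. The hypothesis on $g_0$ cannot be omitted, see Proposition~\ref{prop:ex}. We do not know whether Theorem~\ref{thm:qi} holds for bi-Lipschitz classes.\medskip

The proof realizes operator perturbations of $D^g$ by changes of the metric, using many small handles. Such handles are shortcuts, and on an open manifold they can destroy completeness. The main point is to enclose them in walls of a fixed thickness, at a spectral cost that does not depend on the local geometry.

Several ingredients have precedents. For the Laplacian, homogenization with many small holes or handles is well established, see \cite{MK,AP}. Our treatment of thin surgeries follows ideas of \cite{BD,ADH}. The algebraic step is a linear version of the construction of generating functions in symplectic topology \cite{LS}. The counterexample is modelled on one of Yu \cite{Yu}.

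\subsection*{Structure of the article}
Section~\ref{sec:pre} collects the analytic and $K$-theoretic tools. Section~\ref{sec:steps} reduces the problem to four propositions, which are proved in Sections~\ref{sec:worm} to~\ref{sec:stab}. The two theorems are deduced in Section~\ref{sec:proof}. The appendix contains the counterexample.

\section{Preliminaries}\label{sec:pre}

The letters $Y\subset Y'\subset X$ denote compact polyhedra. A \emph{family} of metrics $(g_x)_{x\in X}$ is continuous in the compact-open $C^\infty$-topology. We mostly suppress $x$. All estimates and limits are uniform in $x$.

\subsection{One Hilbert space for all metrics}

Fix a complete metric $g_0$. We use the real spinor bundle with fibre $\Cl_n$, where $e_i^2=-1$. Let $\cH$ be the space of $L^2$-spinors with values in half-densities. All Hilbert spaces are separable graded right $\Cl_n$-modules, and all operators are $\Cl_n$-linear. We complexify to form resolvents. A \emph{perturbation} is a bounded odd self-adjoint operator. An operator $K$ is \emph{supported in} $U$ if $K=1_UK1_U$.

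By the identification of \cite{BG}, every $D^g$ acts on $\cH$. In an oriented chart with a spin frame,
\begin{equation}\label{eq:loc}
D^g=\textstyle\sum_i a^i\partial_i+a^0 .
\end{equation}
Here the $a^i$ are Clifford multiplications by vectors that depend smoothly on the point and on the value of $g$. The term $a^0$ is affine in $\partial g$, with coefficients that depend smoothly on the same data. Conformal covariance reads
\begin{equation}\label{eq:conf}
D^{f^2g}=f^{-1/2}D^gf^{-1/2}.
\end{equation}
At a point $z$ of the chart, the spin frame determines a $g$-orthonormal basis. The affine coordinates $y$ with origin $z$ and this basis are called \emph{adapted}. Trivializing half-densities by $|dy|^{1/2}$, we have $D^g=D_0+O(|y|)\partial+O(1)$ with $D_0=\sum e_i\partial_{y_i}$.

\subsection{Lagrangians}

Let $H^{op}$ be $H$ with the opposite grading. On $H\oplus H^{op}$ put $\omega((q,p),(q',p'))=\langle q,p'\rangle-\langle p,q'\rangle$. A \emph{Lagrangian} on $H$ is a graded submodule $L\subset H\oplus H^{op}$ equal to its $\omega$-orthogonal. Examples are the graphs of odd self-adjoint operators, which we identify with the operators, and $\infty=0\oplus H^{op}$. Every Lagrangian is a direct sum of these two types. So it has a functional calculus on $C_0(\RR)$ and a resolvent $R_L=(L+i)^{-1}$, both zero on the summand $\infty$. Since $\|p\pm iq\|=\|(q,p)\|$ on $L$, we have
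\begin{equation}\label{eq:delta}
\delta(L,L'):=\|R_L-R_{L'}\|=\sup\{|\omega(v,v')|: v\in L,\ v'\in L',\ \|v\|,\|v'\|\leq1\}.
\end{equation}
We call $L$ \emph{invertible} if $\|R_L\|<1$.

For perturbations $b,c$ and an even invertible $a$ we have three \emph{moves}:
\[L+c=\{(q,p+cq)\},\qquad S_bL=\{(q+bp,p)\},\qquad a_*L=\{(aq,a^{*-1}p)\},\]
where $(q,p)$ runs through $L$. They preserve $\omega$. By \eqref{eq:delta} they are Lipschitz in $L$, and norm continuous in $a,b,c$ uniformly in $L$. The last two preserve invertibility.

As $C_c^\infty$ is a core for $D^g$, formula \eqref{eq:delta} also gives the following lemma. It allows us to perform infinitely many modifications in succession.

\begin{lemma}\label{lem:limit}
Let $g$ be complete. Suppose that for each $\psi\in C_c^\infty$ the pair $(\psi,D^g\psi)$ lies in $L_j$ for all large $j$. Then $\delta(D^g,L_0)\leq\sum_j\delta(L_j,L_{j+1})$.
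\end{lemma}

\subsection{Convergence results}

Let $s$ be the distance from an embedded curve $\gamma$. Choose a smooth monotone function $\zeta$ that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Near a compact part of $\gamma$ put $\chi_m=\zeta(m^{-1}\log|\log s|)$. These functions equal $1$ near $\gamma$, and their supports shrink to $\gamma$. The codimension is at least two, so Hardy's inequality bounds $\|\psi/(s\log s)\|$ near $\gamma$ by $\|\psi\|_{H^1}$. Hence
\begin{equation}\label{eq:hardy}
\big\|(|d\chi_m|+1_{\supp\chi_m})\psi\big\|\leq Cm^{-1}\|\psi\|_{H^1}.
\end{equation}

\begin{lemma}\label{lem:conv}
Let $g,g_m$ be families of complete metrics that agree outside a compact set $\Lambda$. Let $K,K_m$ be uniformly bounded perturbations supported in $\Lambda$, with $K_m\to K$ weakly. Assume that
\begin{enumerate}[(a)]
\item $g_m-g$ tends to zero in $C^0$ and is bounded in $C^1$, or
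\item $g_m=g+\chi_m(g'-g)$ for a family of metrics $g'$ defined near $\gamma$.
\end{enumerate}
Then $\delta(D^{g_m}+K_m,D^g+K)\to0$. For each compact domain $\Lambda'$, the resolvents are uniformly bounded as maps to $H^1(\Lambda')$.
\end{lemma}

\begin{proof}
For $\psi$ supported in a chart, the Clifford relations and an integration by parts in \eqref{eq:loc} give
\[\|\partial\psi\|\leq C\|D^{g_m}\psi\|+C\|(1+|\partial g_m|)\psi\|.\]
This proves the second claim; in case (b) one uses \eqref{eq:hardy} to absorb the last term.

Let $\Lambda'$ be a neighbourhood of $\Lambda$. The difference $E_m$ of the two operators is symmetric, supported in $\Lambda$, and uniformly bounded from $H^1(\Lambda')$ to $L^2$. For fixed $\phi,\psi$ we have $\langle E_m\phi,\psi\rangle\to0$. In case (a) this holds because $\partial(g_m-g)\to0$ weakly, and in case (b) by \eqref{eq:hardy}.

Now let $\phi_m,\psi_m$ have graph norm at most one for the two operators. Along a subsequence they converge on $\Lambda'$ to some $\phi,\psi$, weakly in $H^1$ and strongly in $L^2$. Then
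\[\langle E_m\phi_m,\psi_m\rangle=\langle E_m\phi_m,\psi_m-\psi\rangle+\langle\phi_m-\phi,E_m\psi\rangle+\langle E_m\phi,\psi\rangle\to0 .\]
The parameter $x$ may vary with $m$ here, so \eqref{eq:delta} gives the first claim.
\end{proof}

\begin{lemma}\label{lem:conf}
Let $g$ be complete and let $f>0$ be smooth and equal to $1$ outside a compact set. If $\|(f-1)R_{D^g}\|\leq\eps\leq\frac12$, then $\delta(D^{f^2g},D^g)\leq8\eps$.
\end{lemma}

\begin{proof}
Put $h=|f-1|$ and $Q=(D^g+if)^{-1}$. A Neumann series bounds $\|hQ\|$, $\|Qh\|$ and $\|Q-R_{D^g}\|$ by $2\eps$. The three lines theorem gives $\|h^{1/2}Qh^{1/2}\|\leq2\eps$. By \eqref{eq:conf} the new resolvent is $f^{1/2}Qf^{1/2}$, and $|f^{1/2}-1|\leq\min(h,h^{1/2})$.
\end{proof}

\subsection{Coarse structures and the index}

We treat two cases simultaneously. A collection of subsets of $M$ is \emph{small} if
\begin{enumerate}
\item[(E)] it refines a locally finite collection of connected, relatively compact open sets, respectively
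\item[(Q)] its members have uniformly bounded $g_0$-diameter. In this case $g_0$ is assumed to be finitely colourable.
\end{enumerate}
A family $g$ is \emph{admissible} if the unit balls of all the $g_x$ together form a small collection. Since the $d_{g_x}$ are length metrics, any other positive radius gives the same notion. Admissible metrics are complete. In case (Q), admissibility means $d_{g_0}\leq kd_{g_x}+k$ for some $k$ and all $x$.

\begin{lemma}\label{lem:col}
Every small collection refines a small, locally finite collection of connected open sets, coloured with finitely many colours so that sets of the same colour are disjoint. In case {\upshape(E)}, every family of complete metrics is admissible.
\end{lemma}

\begin{proof}
In case (Q) let the diameters be less than $R$. Take a coloured cover for the distance $3R$, and pass to the components of the open $R$-neighbourhoods of its members. Each component contains an $R$-ball, which gives local finiteness.

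In case (E) we may start with a locally finite collection of connected, relatively compact open sets. Choose a compact exhaustion $(\Lambda_j)$ such that each member meeting $\Lambda_j$ lies in $\Lambda_{j+1}$. Let $O_j$ be the union of the members that meet $\Lambda_j$ but not $\Lambda_{j-1}$. Take the components of the $O_j$, coloured by the parity of $j$.

Finally let $g$ be a family of complete metrics and $\Lambda$ a compact set. For each $x$, the complement of some compact set has $g_x$-distance more than $1$ from $\Lambda$, and this persists for nearby parameters. So the union over $x$ of the $1$-neighbourhoods of $\Lambda$ is relatively compact. Thickening a locally finite cover by connected, relatively compact open sets in this way gives another such cover.
\end{proof}

Fix a small, locally finite partition $M=\bigsqcup_jW_j$ into Borel sets with nonempty interior. We consider spaces $H=\bigoplus_jH_j$, for example $\cH=\bigoplus_jL^2(W_j)$. Take the bounded families $(a_x)_{x\in X}$ of operators whose blocks $a_{ij}$ are compact and norm continuous in $x$, and for which $\{W_i\cup W_j\mid a_{ij}\neq0\}$ is small. Their closure is a graded $C^*$-algebra $A_X(H)$. Let $A_{X,Y}(H)$ be the closure of those that vanish over $Y$. A neighbourhood retraction onto $Y$ shows that
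\[0\to A_{X,Y}\to A_X\to A_Y\to0\]
is exact. We have $A_{pt}(\cH)=C^*M\otimes\Cl_n$, where $C^*M$ is the real Roe algebra of the coarse structure (E) or (Q). Put $G(X,Y)=K_0(A_{X,Y}(\cH))$.

A \emph{family of Lagrangians} is one whose functional calculus takes values in $A_X(H)$. This property is preserved by the moves if $b,c\in A_X(H)$ and $a$ is an invertible multiplier. We use the description of graded $K$-theory by graded homomorphisms from $C_0(\RR)$, see \cite{Tr} and \cite[Sec.~2]{Ze}. Every $H$ embeds into $\cH$ by an even block diagonal isometry, and the induced map in $K$-theory does not depend on the choice. So $G(X,Y)$ consists of the families of Lagrangians that equal $\infty$ over $Y$, modulo
\begin{itemize}
\item $\delta$-continuous homotopies of such families,
\item addition of summands $\infty$, and
\item even block diagonal unitaries.
\end{itemize}

A family $L$ is \emph{invertible over $Y$} if $\sup_Y\|R_L\|<1$. Let $\lambda>0$ be a lower bound for its spectral gap over $Y$, and put $h(t)=-t/\max(t^2,\lambda^2)$. Then $S_{h(L)}L=\infty$ over $Y$, and we define
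\begin{equation}\label{eq:ind}
\ind L=[S_{h(L)}L]\in G(X,Y).
\end{equation}
The index is constant along paths that are invertible over $Y$, and nearby families are joined by such paths. It is also invariant under $a_*$, because $a\oplus a^{-1}$ is connected to the identity.

\begin{lemma}\label{lem:K}
If $g$ is admissible, then $D^g$ is a family of Lagrangians. The inclusion $C_0(X\setminus Y)\otimes A_{pt}\to A_{X,Y}$ is an isomorphism in $K$-theory. In particular, $G$ is homotopy invariant and $G(D^k,S^{k-1})=KO_{n+k}(C^*M)$.
\end{lemma}

\begin{proof}
Let $h\in C_0(\RR)$ have compactly supported Fourier transform. By finite propagation speed, $h(D^g)$ satisfies the support condition. It is $*$-strongly continuous in $x$, since $C_c^\infty$ is a common core. Each block is collectively compact by Rellich's theorem, and therefore norm continuous.

For a complex $C^*$-algebra $B$, let $C^*(M;B)$ be the closure of the bounded matrices with entries in $B\otimes\mathbb K$ that satisfy the support condition. The functor $B\mapsto K_*(C^*(M;B))$ is split exact and stable. By Higson's theorem \cite[Thm.~3.2.2]{Hig}, every such functor is homotopy invariant. Induction over cells with the exact sequence above now proves the complexified second claim. A homomorphism of real $C^*$-algebras is an isomorphism in $K$-theory if its complexification is, see \cite{Sch}.
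\end{proof}

\section{Steps to prove Theorems~\ref{thm:ends} and~\ref{thm:qi}}\label{sec:steps}

\subsection{Absorbing perturbations into the metric}

The first step is local.

\begin{proposition}[Proved in Section~\ref{sec:worm}]\label{prop:local}
Let $g$ be a family of complete metrics. Let $\Omega\subset X\times M$ be open, with connected or empty slices $\Omega_x$. Let $K$ be a norm continuous family of compact perturbations, with $K_x$ supported in $\Omega_x$. For every $\eps>0$ there is a family $g'$, equal to $g$ outside a compact subset of $\Omega$, with $\delta(D^{g'},D^g+K)<\eps$.
\end{proposition}

This gives no control of distances inside $\Omega$. The second step supplies that control.

\begin{proposition}[Proved in Section~\ref{sec:walls}]\label{prop:walls}
Let $g$ be admissible and let $c\in A_{X,Y}(\cH)$ be a perturbation. For every $\eps>0$ there is an admissible family $g'$, equal to $g$ over $Y$, with $\delta(D^{g'},D^g+c)<\eps$.
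\end{proposition}

\subsection{Stabilization}

A \emph{stabilizer} is a space $E=\bigoplus_jE_j$ with all $E_j$ finite-dimensional, together with a block diagonal odd self-adjoint unitary $e$. For $t=0$ we read $t^{-1}e$ as $\infty$.

\begin{proposition}[Proved in Section~\ref{sec:stab}]\label{prop:stab}
Let $g$ be admissible, $(E,e)$ a stabilizer and $\eps>0$. There are an even block diagonal unitary $U\colon\cH\oplus E\to\cH$ and an admissible family $g^t$ over $X\times[0,1]$ with $g^0=g$ and $\delta(D^{g^t},U_*(D^g\oplus t^{-1}e))<\eps$.
\end{proposition}

\begin{proposition}[Proved in Section~\ref{sec:stab}]\label{prop:alg}
Let $L$ be a family of Lagrangians on $H$ that is invertible over $Y$. Let $\xi\in G(X,Y')$ map to $\ind L\in G(X,Y)$. Then there are a stabilizer $(E,e)$ and a perturbation $c\in A_{X,Y}(H\oplus E)$ such that $(L\oplus e)+c$ is invertible over $Y'$ and has index $\xi$.
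\end{proposition}

\subsection{The homotopy type}

Let $\mathcal A$ be the simplicial set whose $k$-simplices are the admissible families over $\Delta^k$. Let $\Ainv\subset\mathcal A$ consist of those for which $D^g$ is invertible over $\Delta^k$.

\begin{proposition}\label{prop:main}
$\Ainv$ is nonempty if and only if $\ind D^{g_0}=0$ in $KO_n(C^*M)$. In this case the index difference is a weak equivalence $\Ainv\simeq\bK_{n+1}(C^*M)$.
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the simplicial set of graded homomorphisms $C_0(\RR)\to A_{\Delta^k}(\cH)\hat\otimes\mathbb K$, and let $\mathcal L^{\mathrm{inv}}$ consist of the invertible families. All four simplicial sets are Kan, since families can be glued and pulled back along retractions. The linear paths from $g$ via $g+g_0$ to $g_0$ contract $\mathcal A$. Scaling to $\infty$ contracts $\mathcal L^{\mathrm{inv}}$.

The norm continuous simplices of $\mathcal L$ form the singular complex of $\bK_n(C^*M)$. By Lemma~\ref{lem:K}, their inclusion is an isomorphism on the homotopy groups based at $\infty$. Hence $\Omega\mathcal L\simeq\bK_{n+1}(C^*M)$ and $\pi_k(\mathcal L,\mathcal L^{\mathrm{inv}})=G(D^k,S^{k-1})$. The \emph{index difference} is the map that $g\mapsto D^g$ induces between the homotopy fibres of $\Ainv\to\mathcal A$ and $\mathcal L^{\mathrm{inv}}\to\mathcal L$. It sends a family over $S^{k-1}$ to the index of any admissible extension to $D^k$.

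Let $g$ be admissible with $D^g$ invertible over $Y$, and let $\xi\in G(X,Y')$ lift its index. Choose $(E,e)$ and $c$ by Proposition~\ref{prop:alg}. With $\eps$ sufficiently small, apply Proposition~\ref{prop:stab}, and then Proposition~\ref{prop:walls} to $g^1$ and $UcU^*$. We obtain an admissible family $g'$ such that $D^{g'}$ is invertible over $Y'$ and has index $\xi$. Moreover $g^t|_Y$ is a homotopy in $\Ainv$ from $g|_Y$ to $g'|_Y$.

We use this for three triples $(X,Y',Y)$. The triple $(pt,pt,\emptyset)$ shows that $\Ainv\neq\emptyset$ if the index vanishes. The converse holds since $\mathcal A$ is connected. The triple $(D^k,S^{k-1},pt)$ with constant $g$ shows that the index difference is surjective on $\pi_{k-1}$, because $G(D^k,pt)=0$. The triple $(D^k,D^k,S^{k-1})$ shows that a family over $S^{k-1}$ with vanishing index difference extends to $D^k$ in $\Ainv$. This is injectivity, including the case $k=1$.
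\end{proof}

\section{Wormholes---Proof of Proposition~\ref{prop:local}}\label{sec:worm}

\subsection{Thin axial regions}

An \emph{axial region} is an open set with an isometric $O(n-1)$-action of the following kind. The fixed set, called the axis, is a curve. Its complement is a warped product $(\Sigma\times S^{n-2},h+w^2\sigma_{n-2})$ over a surface, where $\sigma_{n-2}$ is the round metric and the spheres carry the bounding spin structure.

\begin{lemma}\label{lem:thin}
Let the complete spin manifolds $N,N'$ agree outside compact subsets $\Lambda,\Lambda'$ of axial regions $W,W'$, with $W\setminus\Lambda=W'\setminus\Lambda'$. Let $\chi,\chi_0\colon W\to[0,1]$ be compactly supported Lipschitz functions with $\chi=1$ near $\Lambda$ and $\chi_0=1$ on $\supp\chi$. Extend both by $1$ to $\Lambda'$. Suppose that $w\leq\eps^2$ and $w|d\chi|\leq\eps$ on $\supp\chi$ in both manifolds. Then the resolvents $R,R'$ of the Dirac operators satisfy
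\[\|\chi R\|+\|\chi R'\|+\|R'(1-\chi)-(1-\chi)R\|\leq C\eps,\]
where $C$ depends only on bounds for $w$ and $|d\chi_0|$ on $\supp\chi_0$.
\end{lemma}

\begin{proof}
Dividing the metric by $w^2$ gives a product with $S^{n-2}$. On compactly supported spinors its Dirac operator is bounded below by $\frac{n-2}2\geq\frac12$. By \eqref{eq:conf},
\[\|w^{-1/2}\psi\|\leq2\|w^{1/2}D\psi\|\]
for $\psi\in C_c^\infty(W)$ vanishing near the axis. A cutoff at distance $\eta$ from the axis contributes $O(\eta^{(n-2)/2})$ to the right side, so the inequality holds on all of $C_c^\infty(W)$. Apply it to $\chi_0\psi$. It follows that $1_{\supp\chi}w^{-1/2}R$ has norm at most $C$, and likewise for $R'$ and for the adjoints. This bounds the first two terms. The operator in the third term is $-R'\,d\chi\cdot R$, which is bounded in the same way.
\end{proof}

\subsection{Reduction to a discrete perturbation}

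Let $U$ be open and connected. Call a compact perturbation $K$ supported in $U$ \emph{absorbable} if the following holds for every $X$, every family $g$ of complete metrics and every $\eps>0$. There is a family $g^t$ over $X\times[0,1]$ with $g^0=g$, equal to $g$ outside a compact subset of $U$, such that $\delta(D^{g^t},D^g+tK)<\eps$.

It suffices to show that all such $K$ are absorbable. Indeed, with a partition of unity $(\theta_i)$ on $X$, the family in Proposition~\ref{prop:local} is approximated by a finite sum $\sum\theta_i(x)K_i$. Here $K_i$ is supported in a connected open set $U_i$ with $\supp\theta_i\times U_i\subset\Omega$. We absorb the $K_i$ one after another, putting $t=\theta_i(x)$.

Norm limits of absorbable operators are absorbable. So are sums: apply the definition for the second summand to the family over $X\times[0,1]$, and restrict to the diagonal. Now approximate $K$ by a Hilbert--Schmidt operator, and its kernel by a step function that vanishes near the diagonal. The values of the kernel are odd elements of $\Cl_n$. These are positive combinations of elements $u\in\mathrm{Spin}(n)e_1$. We may therefore assume that
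\[K\psi=k\Big(1_{Q_-}\,u\int_{Q_+}\psi+1_{Q_+}\,u^*\int_{Q_-}\psi\Big),\qquad k>0 .\]
Here $Q_\pm\subset U$ are disjoint and are the unit cubes of two charts with spin frames.\medskip

Divide $Q_\pm$ into $m^n$ equal cubes, and each of these into $m^n$ small cubes of side $d=m^{-2}$. Pair the centre $p$ of the $j$th small cube in the $i$th cube of $Q_-$ with the centre $q$ of the $i$th small cube in the $j$th cube of $Q_+$. As $m\to\infty$, the pairs $(p,q)$ equidistribute in $Q_-\times Q_+$.

We use adapted coordinates $y$ at each centre $z$, and write $\mu_zd^n$ for the $y$-volume of its small cube. Let $\ell$ be a small fixed multiple of $d$. We choose it so that $\{|y|\leq3\ell\}$ lies in the interior of the small cube for every metric in the convex hull of the $g_x$. Interpolating with a cutoff at scale $\ell$, we obtain a family $\hat g$ that equals $dy^2$ on all the balls $\{|y|\leq2\ell\}$. It satisfies Lemma~\ref{lem:conv}(a). On each ball we pass to the parallel spin frame with the given value at the centre, so that $D^{\hat g}=D_0$ there.

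Let $\vartheta$ be a radial cutoff at scale $\ell$, equal to $1$ for $|y|\leq\ell/2$ and to $0$ for $|y|\geq\ell$. The function
\[\varrho=-\frac{\partial_{|y|}\vartheta}{|S^{n-1}|\,|y|^{n-1}}\]
has integral one. Placed at $z$, it defines a map $\varrho_z\colon\Cl_n\to\cH$ of norm $C\ell^{-n/2}$. For each pair define $r=r_{pq}(x,t)$ by
\[r^{n-1}=\max\big\{tkd^n\sqrt{\mu_p\mu_q}/|S^{n-1}|,\ r_0^{n-1}\big\}.\]
The number $r_0\in(0,d^2]$ will be chosen later. We have $r\leq r_1:=Cd^{n/(n-1)}$, and $r_1/\ell\to0$. Put
\[T=D^{\hat g}+\sum_{(p,q)}|S^{n-1}|\,r^{n-1}\big(\varrho_pu\varrho_q^*+\varrho_qu^*\varrho_p^*\big).\]
The sum is uniformly bounded. Tested on smooth spinors it gives Riemann sums for $tK$, up to $o(1)$. By Lemma~\ref{lem:conv},
\begin{equation}\label{eq:T}
\delta(T,D^g+tK)\to0\qquad(m\to\infty)
\end{equation}
uniformly in $x,t,r_0$, and $R_T$ is uniformly bounded into $H^1$ on compact sets.

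\subsection{Attaching handles}

For each pair remove the two \emph{holes} $\{|y|<r\}$. Glue their boundaries by the conformal map
\[y\mapsto y'=-r^2u^*yu/|y|^2\]
from the coordinates at $p$ to those at $q$. On $|y|=r$ the element $r^{-1}yu\in\mathrm{Spin}(n)$ lifts the differential of the inverse map. We glue spinors by $\psi(y)=r^{-1}yu\,\psi(y')$. The same formulas hold with $p,q$ interchanged and $u^*$ in place of $u$.

Multiply the metric by $F^2$, where $F\in[\frac12,1]$ is a fixed smooth function of $|y|/r$ that equals $r/|y|$ near $|y|=r$ and $1$ for $|y|\geq2r$. The result is a smooth complete spin manifold $N$. We regard $L^2(N)$ as a subspace of $\cH$, and extend the resolvent $R_N$ of its Dirac operator by zero.

\begin{lemma}\label{lem:worm}
$\|R_N-R_T\|\leq Cr_1/\ell$, with $C$ independent of $m$ and $r_0$.
\end{lemma}

\begin{proof}
We use the method of images. For $r\leq|y|\leq\ell$ near $p$ put
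\[(I\psi)(y)=r^{n-1}|y|^{-n}\,yu\,\psi(y'),\]
and symmetrically near $q$. This Kelvin transform satisfies $D_0I\psi=r^2|y|^{-2}ID_0\psi$. By a change of variables, $\|I\psi\|$ is at most the norm of $r|y'|^{-1}\psi$ on the opposite hole. Hardy's and Poincar\'e's inequalities on the balls of radius $\ell$ therefore give
\begin{equation}\label{eq:images}
\|1_{\{|y|\leq2r\}}\psi\|+\|\vartheta I\psi\|+\|d\vartheta\cdot I(\psi-\varrho^*\psi)\|\leq C\frac{r_1}\ell\|\psi\|_{H^1}.
\end{equation}
Here $\varrho^*\psi$ is the constant $\varrho_z^*\psi$ on the ball around $z$, and all norms are taken over the union of the balls. By the definition of $\varrho$ we have $d\vartheta\cdot I(\varrho^*\psi)=(T-D^{\hat g})\psi$.

Given $\varphi\in L^2(N)$ of norm one, let $\psi=R_T(F^{1/2}\varphi)$. In the holes $D_0\psi=-i\psi$. Outside the holes put $\tilde\psi=\psi+\vartheta I\psi$. This spinor satisfies the gluing condition, so $F^{1/2}\tilde\psi$ lies in the domain of $D^N$. By \eqref{eq:conf} and \eqref{eq:images},
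\[(D^N+i)F^{1/2}\tilde\psi=F^{-1/2}(D^{\hat g}+iF)\tilde\psi=\varphi+O(r_1/\ell).\]
Thus $R_N\varphi=\psi+O(r_1/\ell)$. Finally $\|R_T1_{\{|y|\leq2r\}}\|=O(r_1/\ell)$, by \eqref{eq:images} applied to $R_T^*$.
\end{proof}

\subsection{Cancelling the handles}

It remains to turn the manifolds $N$ into a family of metrics on $M$ that starts at $g$.\medskip

\emph{The model.} Let $Z\subset\RR^n$ be the union of the closed $\ell$-balls around $\pm2\ell e_1$ and the segment between these two points. Let $N_r$ be $\RR^n$ with a handle of radius $r$ between the two points, glued with $u=\pm e_1$. It is an axial region. Its orbit space is a half-plane with an untwisted band attached. One boundary component is a circle, formed by the part of the segment between the holes.

For $\eta\ll r$ remove the collar $\{w<\eta\}$ of this circle and glue in a disc. Extend $h$ and $w$ over the disc with $0<w\leq2\eta$. This is a surgery of codimension $n-1$. The new orbit space is a half-plane, so the new manifold is equivariantly diffeomorphic to $\RR^n$. Its spin structure is bounding on the orbits, and hence extends from the common part to $N_r$. This selects one of the two signs in $u=\pm e_1$; call the resulting element $u_0$. By continuity it does not depend on $r$ or $\eta$.

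Make these choices smoothly in $r\in[r_0,r_1]$, with $\eta\ll r_0$. For $r=r_0$ take the diffeomorphism to be the identity outside the $3r_0$-neighbourhood of the segment. Continue it in $r$ by the equivariant Ehresmann theorem. We can keep it the identity outside the union $V_0$ of that neighbourhood and the two balls of radius $3r_1$. This gives a continuous family $\bar g_r$ of invariant metrics on $\RR^n$, Euclidean outside $V_0$.\medskip

\emph{Embedding the model.} Changing the spin frame at $p$ by $v\in\mathrm{Spin}(n)$ replaces $u$ by $v^{-1}u$. So we may assume $u=u_0$. The frames at $p$ and $q$ then identify neighbourhoods of the two balls of $Z$ with subsets of $(M,\hat g)$, isometrically and with their spin structures.

For one parameter $x$, join the balls of each pair by a framed arc, within a compact subset of $U$ that does not depend on $m$. As $n\geq3$, the arcs can be chosen disjoint from each other and from the other balls. This extends the identifications to disjoint embeddings of a neighbourhood of $Z$. A full twist of the framing changes the sign of the lift to the spin structure at one end. We can thus arrange that the lifts given on the two balls extend as well.

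For the other parameters, move the balls along the linear path of metrics and extend this isotopy inside the small cubes. We obtain embeddings that depend continuously on $x$.

Let $\check g$ arise from $\hat g$ as in Lemma~\ref{lem:conv}(b), where $g'$ is the Euclidean metric of the model. The embeddings are isometric for $\check g$ on a fixed neighbourhood of $Z$. For fixed $m$, the resolvent changes arbitrarily little along the linear path from $\hat g$ to $\check g$. The same holds on $N$, uniformly in the radii, since the proof of Lemma~\ref{lem:conv} only uses a neighbourhood of the arcs that stays away from the holes.\medskip

\emph{The family.} Insert $\bar g_r$, with $r=r_{pq}(x,t)$, into $\check g$ for each pair. Call the resulting metric $\tilde g^t$. Let $V\subset M$ be the union of the copies of $V_0$. We choose in this order: $m$ large, the cutoff for $\check g$ thin, $r_0$ small, and $\eta$ small.

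The volume of $V$ is then small, so $\|1_VR_T\|$ is small by Sobolev's inequality. Apply Lemma~\ref{lem:thin} to the surgeries, with $\chi$ a logarithmic cutoff between $w=2\eta$ and $w=\sqrt\eta$. Together with Lemma~\ref{lem:worm}, it shows that the resolvent of $\tilde g^t$ is close to $1_{M\setminus V}R_T1_{M\setminus V}$. Here we use that all identifications are the identity outside $V$. By \eqref{eq:T}, $D^{\tilde g^t}$ is close to $D^g+tK$.

Finally join $g$, $\hat g$, $\check g$ and $\tilde g^0$ by linear paths. Along the first two the resolvent stays close to that of $D^g$, by Lemma~\ref{lem:conv}. Along the third, the metrics in the model are invariant and change only in the $3r_0$-neighbourhood of the segment, where $w\leq Cr_0$. So Lemma~\ref{lem:thin} applies, with a logarithmic cutoff between the distances $4r_0$ and $\sqrt{r_0}$ from the segment. Run through the three paths in a short initial time interval, and then through $\tilde g^t$. This shows that $K$ is absorbable.\qed

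\section{Walls---Proof of Proposition~\ref{prop:walls}}\label{sec:walls}

We may assume that $c$ lies in the dense subalgebra used to define $A_{X,Y}$. The sets $W_i\cup\bigcup_{c_{li}\neq0}W_l$ form a small collection. Assign to each of them a set from Lemma~\ref{lem:col} that contains it. Let $P_\nu$ be the projection onto the sum of those $L^2(W_i)$ whose assigned set has colour $\nu$. Then $c=\sum_\nu\frac12(cP_\nu+P_\nu c)$.

Finitely many summands can be absorbed in succession. So it suffices to treat $c=\sum_jK_j$ with $\|K_j\|\leq1$, where the $K_j$ are norm continuous families of compact perturbations. They are supported in disjoint connected open sets $U_j$ that form a small, locally finite collection.

After a small change in norm, $K_j$ is supported in finitely many disjoint closed coordinate cubes in $U_j$, and vanishes outside an open set $X_j\subset X$ whose closure misses $Y$. Choose a continuous $\lambda_j\colon X\to[0,1]$ that is $1$ on $X_j$ and $0$ on $Y$. Fix a small $\tau\in(0,1)$, \emph{the same for all $j$}.

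\subsection{Concentrating the perturbation}

Fix $j$ and write $K=K_j$, $D=D^g$. Subdivide the cubes into cubes $Q_a$ of side comparable to $d$, with centres $z_a$. We use adapted coordinates at $z_a$. Let $v_a$ be the $y$-volume of $Q_a$, and put
\[\rho_a=v_a^{1/(n-1)},\qquad B_a(s)=\{|y|<s\rho_a\}.\]
Note that $\rho_a\ll d$. Define $\Phi,\bar\Phi\colon\bigoplus_a\Cl_n\to\cH$ by
\[\bar\Phi_a=v_a^{-1/2}1_{Q_a},\qquad \Phi_a=v_a^{1/2}|B_a(1)|^{-1}1_{B_a(1)} .\]
Then $\bar\Phi$ is an isometry and $\|\Phi_a\|^2=C\rho_a^{-1}$. Put $\kappa=\bar\Phi^*K\bar\Phi$, so that $\bar\Phi\kappa\bar\Phi^*\to K$ as $d\to0$. Let
\[f=1+\lambda_j\tau\sum_a\rho_a^{-1}\vartheta(y/\rho_a),\]
where now $\vartheta$ is a cutoff equal to $1$ on the ball of radius $2$ and supported in the ball of radius $3$. We will compare $D+K$ with
\[T=f^{-1/2}(D+\Phi\kappa\Phi^*)f^{-1/2}=D^{f^2g}+\tilde K_j .\]
Here $\tilde K_j$ is supported in $\bigcup_aB_a(1)$, and $\|\tilde K_j\|\leq C/\tau$. In this subsection $C$ depends only on $n$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $d\to0$ and may depend on $j$ and $\tau$.

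\begin{lemma}\label{lem:wall}
Let $d$ be small enough. Let $\tilde\psi,\phi\in C_c^\infty(M)$ have graph norm at most one over $U_j$, for $T$ and $D+K$ respectively. Then
\[|\langle T\tilde\psi,\phi\rangle-\langle\tilde\psi,(D+K)\phi\rangle|\leq C\tau^{1/2}.\]
\end{lemma}

\begin{proof}
Put $\psi=f^{-1/2}\tilde\psi$, $u=T\tilde\psi$, $q=\kappa\Phi^*\psi$ and $\beta=f^{1/2}-1$. The function $\beta$ is supported in the balls $B_a(3)$, where $0\leq\beta\leq(\tau/\rho_a)^{1/2}$. We have
\begin{equation}\label{eq:source}
D\psi=u+\textstyle\sum_as_a,\qquad s_a=1_{Q_a}\beta u-\Phi_aq_a .
\end{equation}
So the expression to be estimated equals
\begin{equation}\label{eq:pair}
-\langle u,\beta\phi\rangle-\langle\beta\psi,(D+K)\phi\rangle+\langle\kappa\Phi^*\psi,\Phi^*\phi\rangle-\langle K\psi,\phi\rangle .
\end{equation}

Put $[\varphi]^2=\sum_a\rho_a^{-1}\|\varphi\|^2_{B_a(3)}$, so that $\|\beta\varphi\|\leq\tau^{1/2}[\varphi]$. Let $\bar\varphi_a$ be the mean of $\varphi$ over $Q_a$. Hardy's and Poincar\'e's inequalities give $\|\varphi-\bar\varphi_a\|_{B_a(3)}=O(\rho_a)\|\partial\varphi\|_{Q_a}$. Since $\rho_a^{n-1}=v_a$, it follows that
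\begin{equation}\label{eq:avg}
[\varphi]\leq C\|\varphi\|+o(1)\|\varphi\|_{H^1},\qquad |\Phi^*\varphi-\bar\Phi^*\varphi|=o(1)\|\varphi\|_{H^1},
\end{equation}
with norms over $\bigcup Q_a$. By interior elliptic estimates $\|\phi\|_{H^1}=O(1)$. In view of \eqref{eq:pair} it remains to prove
\begin{equation}\label{eq:claim}
|\Phi^*\psi-\bar\Phi^*\psi|\leq C\tau^{1/2}+o(1),\qquad[\psi]\leq C+o(1).
\end{equation}

Where $\kappa\neq0$ we have $f\geq\tau/\rho_a$ on $B_a(1)$. This gives the preliminary bound $|q|\leq C\tau^{-1/2}$. Hence
\begin{equation}\label{eq:s}
\textstyle\sum_a\rho_a\|s_a\|^2\leq C(\tau+|q|^2)=O(1).
\end{equation}
The operator $D_0^{-1}$ is convolution with a multiple of $y/|y|^n$. As $s_a$ is supported in $B_a(3)$ and $n\geq3$,
\[\|D_0^{-1}s_a\|+\big\||y|\,\partial D_0^{-1}s_a\big\|\leq C\rho_a\|s_a\| .\]
Let $w_a$ be $D_0^{-1}s_a$ multiplied by a cutoff at scale $d$ that is supported in $Q_a$ and equals $1$ on the concentric cube of half the size. The derivative of the cutoff contributes $O(d^{-n/2})\|s_a\|_{L^1}=O(\rho_a^{1/2})\|s_a\|$ to $Dw_a$. The difference $D-D_0$ contributes $O(\rho_a)\|s_a\|$.

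Put $\psi'=\psi-\sum w_a$. By \eqref{eq:source} and \eqref{eq:s} we get $\|\psi'-\psi\|=o(1)$ and $\|D\psi'\|_{U_j}=O(1)$. So $\|\psi'\|_{H^1}=O(1)$ on the cubes, and \eqref{eq:avg} gives
\[[\psi']\leq C+o(1),\qquad\Phi^*\psi'=\bar\Phi^*\psi+o(1).\]
The kernel of $D_0^{-1}$ is an odd function, so $\Phi_a^*D_0^{-1}\Phi_a=0$. Therefore
\[|\Phi_a^*w_a|=|\Phi_a^*D_0^{-1}(1_{Q_a}\beta u)|\leq C\tau^{1/2}\|u\|_{Q_a}.\]
This proves the first part of \eqref{eq:claim}, and with it $|q|\leq C+o(1)$. Now \eqref{eq:s} gives $[\sum w_a]^2\leq C\sum\rho_a\|s_a\|^2\leq C+o(1)$, which proves the second part.
\end{proof}

Carry this out in all $U_j$ simultaneously, with $d$ depending on $j$. Write $f$ for the total conformal factor and $\tilde K=\sum\tilde K_j$. The terms \eqref{eq:pair} only involve $U_j$, so they can be summed by the Cauchy--Schwarz inequality. We obtain
\begin{equation}\label{eq:total}
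\delta(D^{f^2g}+\tilde K,D^g+c)\leq C\tau^{1/2},\qquad\|\tilde K\|\leq C/\tau .
\end{equation}

\subsection{Insulating the supports}

Choose an embedded circle $\gamma_j\subset U_j$ through all the $z_a$. Define $\chi_m$ using the $g$-distance from $\gamma_j$, and multiply the metric $f^2g$ by $(1+\lambda_j|d\chi_m|_g)^2$. By \eqref{eq:hardy} and Lemma~\ref{lem:conf}, the resolvent changes arbitrarily little if $m=m_j$ is large. Do this for $j=1,2,\dots$ with summable errors. By Lemma~\ref{lem:limit} we get a family $\hat g\geq f^2g$ with $D^{\hat g}$ as close to $D^{f^2g}$ as we wish.

For $x\in X_j$ let $\Omega_{j,x}$ be the union of the balls $B_a(\frac32)$ and a fixed thin open tube around $\gamma_j$ on which $\chi_{m_j}=1$. This set is connected. For $x\notin X_j$ let $\Omega_{j,x}$ be empty. Using Proposition~\ref{prop:local}, absorb $\tilde K_1,\tilde K_2,\dots$ successively in $\Omega_1,\Omega_2,\dots$. Let $g_j$ be the family after $j$ steps and $g'$ the limit.

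We claim that $g'$ is admissible. Outside the sets $\Omega_j$ we have $g'=\hat g\geq g$. Consider a path from $\Omega_{j,x}$ to the complement of $U_j$, after its last point in $\overline{\Omega_{j,x}}$. If that point lies in the closed tube, then $\chi_{m_j}$ drops from $1$ to $0$ along the path, so its length is at least $1$. Otherwise the path crosses a shell $B_a(2)\setminus B_a(\frac32)$. There $f\geq\tau/\rho_a$ and $g\geq\frac14dy^2$, so its length is at least $\tau/4$.

Consequently a path of $g'$-length less than $\tau/4$ either stays in one $U_j$ or has $g$-length less than $\tau/4$. This proves the claim.

In particular $g'$ is complete. Since $\tilde K$ is bounded, the distances between the consecutive Lagrangians $D^{g_j}+\sum_{i>j}\tilde K_i$ can be given an arbitrarily small sum. By Lemma~\ref{lem:limit}, $D^{g'}$ is close to $D^{\hat g}+\tilde K$. With \eqref{eq:total} and $\tau$ small, this proves Proposition~\ref{prop:walls}.\qed

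\section{Stabilization---Proof of Propositions~\ref{prop:stab} and~\ref{prop:alg}}\label{sec:stab}

\subsection{Creating new eigenvalues}

\begin{lemma}\label{lem:shear}
Let $g$ be a family of complete metrics and $B$ an open coordinate ball. Let $b$ be a continuous family of perturbations of a fixed finite-dimensional graded submodule of $L^2(B)$. For every $\eps>0$ there is a family $g'$ with $\delta(D^{g'},S_bD^g)<\eps$. It equals $g$ outside a compact subset of $B$, and for all $x$ with $b_x=0$.
\end{lemma}

\begin{proof}
Write $D=D^g$ and $b=\Phi\kappa\Phi^*$ with a fixed even map $\Phi\colon\Cl_n^N\to L^2(B)$. After a small change, the values of $\Phi$ lie in $C_c^\infty(B)$ and vanish on a smaller ball $B'$. We first find a continuous family of even maps $v\colon\Cl_n^N\to C_c^\infty(B')$, of arbitrarily small norm, with
\[v^*Dv=\beta:=-\Phi^*D\Phi .\]

Let $\zeta_1,\dots,\zeta_N$ be nonzero bump functions with small disjoint supports in $B'$, and let $z_1$ be the first coordinate. The functions $\lambda^{-1/2}\zeta_k\cos\lambda z_1$ and $\lambda^{-1/2}\zeta_k\sin\lambda z_1$ define a map $w\colon\Cl_n^N\oplus\Cl_n^N\to C_c^\infty(B')$. As $\lambda\to\infty$ we have $\|w\|\to0$, and by \eqref{eq:loc}
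\[w^*Dw\to\Theta=\begin{pmatrix}0&\nu\\ \nu^*&0\end{pmatrix},\qquad\nu=\operatorname{diag}\Big(\frac12\int\zeta_k^2a^1\Big).\]
The entries of $\nu$ are nonzero vectors, so $\Theta$ is invertible. Replacing $w$ by $w(\Theta^{-1}w^*Dw)^{-1/2}$, we achieve $w^*Dw=\Theta$. Then $v(\xi)=w(\xi,\frac12\nu^{-1}\beta\xi)$ is as required.

The operator $b'=(\Phi+v)\kappa(\Phi+v)^*$ is close to $b$ and satisfies $b'Db'=0$. Hence $(D-Db'D)(\psi+b'D\psi)=D\psi$, that is, $S_{b'}D=D-Db'D$. Now $Db'D$ is a finite rank perturbation supported in $B$, and Proposition~\ref{prop:local} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Choose balls $B_j\Subset\operatorname{int}W_j$ so small that $\sum_j\operatorname{diam}_gB_j\leq1$ and $\sum_j\|1_{B_j}R_{D^g}\|$ is small. The module $L^2(B_j)$ contains each irreducible graded module infinitely often. So there are even unitaries $L^2(B_j)\oplus E_j\to L^2(B_j)$. Extended by the identity they define $U$, and $U_*(D^g\oplus\infty)$ is close to $D^g$.

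Put $b=U(0\oplus e)U^*=\sum_jb_j$, with $b_j$ supported in $B_j$. Then $U_*(D^g\oplus t^{-1}e)=S_{tb}U_*(D^g\oplus\infty)$ is close to $S_{tb}D^g$. Apply Lemma~\ref{lem:shear} over $X\times[0,1]$ to $tb_1,tb_2,\dots$ with summable errors. Let $g^t_j$ be the successive families and $g^t$ their limit.

The metric has changed only in the $B_j$, so $d_g\leq d_{g^t}+1$. Hence $g^t$ is admissible. Lemma~\ref{lem:limit}, applied to $L_j=S_{t(b_{j+1}+b_{j+2}+\cdots)}D^{g^t_j}$, gives the estimate.
\end{proof}

\subsection{Realizing an index by a perturbation}

\begin{lemma}\label{lem:moves}
Let two families of Lagrangians be joined by a $\delta$-continuous path that is constant over $Y$. Then they are related by finitely many moves with $a-1,b,c\in A_{X,Y}(H)$.
\end{lemma}

\begin{proof}
We may assume that the two families are close. Their orthogonal projections $\Pi,\Pi'$ are then close, and $\Pi-\Pi'$ has entries in $A_{X,Y}$. Conjugation by $J(q,p)=(-p,q)$ turns $\Pi$ into $1-\Pi$, and likewise for $\Pi'$. So the unitary part $\Psi$ of $\Pi'\Pi+(1-\Pi')(1-\Pi)$ commutes with $J$, and hence preserves $\omega$. It carries one Lagrangian to the other, and $\Psi-1$ is small with entries in $A_{X,Y}$. Finally
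\[\Psi=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}1&bd^{-1}\\0&1\end{pmatrix}\begin{pmatrix}d^{*-1}&0\\0&d\end{pmatrix}\begin{pmatrix}1&0\\d^{-1}c&1\end{pmatrix},\]
where $bd^{-1}$ and $d^{-1}c$ are self-adjoint because $\Psi$ preserves $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
Let $\mathcal O$ be the class of families $L'$ such that, for every $\eps>0$, some $L'\oplus\infty$ is $\eps$-close to a family
\begin{equation}\label{eq:O}
a_*\big(((L\oplus e)+c)\oplus\infty\big).
\end{equation}
Here $(E,e)$ is a stabilizer, $c\in A_{X,Y}$, and $a$ is an even invertible multiplier.

This class contains $L$. It is closed under limits, under the moves $a_*$, under adding a stabilizer, and under adding or removing $\infty$. It is also closed under $L'\mapsto L'+c'$ for $c'\in A_{X,Y}$. Indeed, $a_*Q+c'=a_*(Q+a^*c'a)$, and adding a perturbation to $Q_0\oplus\infty$ only adds its compression to $Q_0$.

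We claim that $\mathcal O$ is closed under $S_b$ for all perturbations $b\in A_X(H')$. Approximating the columns of $b$ with summable errors, we may assume $b=PbP$ for a constant even block diagonal projection $P$ with blocks of finite rank. Let $E'=PH'\oplus(PH')^{op}$, and let $e'$ exchange the two summands. The map $v=(1,\frac12b)\colon E'\to H'$ is even and satisfies $ve'v^*=b$. For $s>0$ put
\[a=\begin{pmatrix}1&v\\0&s\end{pmatrix}\quad\text{on }H'\oplus E'.\]
The move $a_*$ fixes $L'\oplus\infty$, and $L'\oplus e'=S_{0\oplus e'}(L'\oplus\infty)$. Therefore
\[a_*(L'\oplus e')=S_{a(0\oplus e')a^*}(L'\oplus\infty)\longrightarrow S_bL'\oplus\infty\qquad(s\to0),\]
which proves the claim.

By \eqref{eq:ind} and Lemma~\ref{lem:moves}, $\mathcal O$ now contains every family that equals $\infty$ over $Y$ and represents $\ind L$. In particular it contains a representative of $\xi$. A sufficiently close family \eqref{eq:O} is invertible over $Y'$ and has index $\xi$. The same is then true of $(L\oplus e)+c$.
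\end{proof}

\section{Proof of Theorems~\ref{thm:ends} and~\ref{thm:qi}}\label{sec:proof}

A compact subset of either colimit in the introduction lies in a finite stage. So the singular simplices are the families for which the defining bounds hold uniformly.

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
We use case (E). By Lemma~\ref{lem:col}, $\Ainv$ is the singular complex of $\Rinv(M)$. If $M$ is closed then $C^*M=\mathbb K$, and (ii) is Proposition~\ref{prop:main}.

Let $M$ be noncompact, with space of ends $\mathcal E$. A collection is small exactly if two conditions hold for each compact set $\Lambda$. First, the members that meet $\Lambda$ have relatively compact union. Second, each member that misses a suitable larger compact set lies in one component of $M\setminus\Lambda$. To see that these suffice, group the members along an exhaustion and connect each group within these components.

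Thus (E) is the continuously controlled coarse structure of the compactification $M\cup\mathcal E$. By \cite[Sec.~6.5]{HR}, the complex Roe algebra of this structure has $K_p=\tilde K_{p-1}(\mathcal E)$. Since $\mathcal E$ is totally disconnected, $K_0$ vanishes, and the index pairing identifies $K_1$ with $\operatorname{Hom}(C(\mathcal E,\ZZ)/\ZZ,\ZZ)$.

Refine partitions of $\mathcal E$ by splitting one set at a time. This gives a basis of $C(\mathcal E,\ZZ)/\ZZ$ that consists of $\mathrm e(M)-1$ characteristic functions, at most countably many. They belong to the sets of ends of domains $M_i\subset M$ with compact smooth boundary.

Compression to $L^2(M_i)$ is a homomorphism from $C^*M$ to the Calkin algebra $\mathcal Q$, and it induces the pairing with the $i$th basis element. We have $KO_p(\prod_i\mathcal Q)=\prod_iKO_{p-1}(\RR)$, and similarly in the complex case. So $C^*M\to\prod_i\mathcal Q$ is an isomorphism in complex $K$-theory, and therefore in real $K$-theory \cite{Sch}. We conclude that
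\[\bK_{n+1}(C^*M)\simeq\textstyle\prod_i\bK_n(\RR).\]
By the partitioned manifold index theorem \cite{Roe,Ze}, compression to a domain with compact boundary $N$ sends $\ind D^{g_0}$ to $\pm\alpha(N)\in KO_{n-1}(\RR)$. Hence the index vanishes if and only if all these $\alpha(N)$ do. Now (i) follows from Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
We use case (Q). By Proposition~\ref{prop:main} it remains to achieve the upper bound on $d_g$. We show that every family $g$ in $\Ainv$ can be deformed within $\Ainv$ to a family with such a bound, and that distances stay below $2d_g+C$ during the deformation. Then the relative homotopy sets of $\Ainv$ and the singular complex of $\Rinv(M,g_0)$ are trivial.

Let $O_j$ be the $g_0$-balls of radius $2$ around a maximal $1$-separated set. Choose disjoint embedded circles $\gamma_j\subset O_j$ that are $1$-dense in $O_j$ for all $g_x$. Define $\chi_m$ using the $g$-distance from $\gamma_j$. Near $\gamma_j$, first multiply $g$ by $(1+t|d\chi_m|_g)^2$, and then by $(1-t(1-\theta_j)\chi_{2m})^2$. Each time $t$ runs from $0$ to $1$. We take $\theta_j>0$ so small that $\gamma_j$ ends up with length at most $1$. If the $m=m_j$ are large enough, a uniform gap is preserved, by \eqref{eq:hardy} and Lemmas~\ref{lem:conf} and~\ref{lem:limit}.

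The metric shrinks only in the second stage, and only where $\chi_m=1$. A path of length less than $1$ that meets this set stays in the tube $\supp\chi_m\subset O_j$. So the deformation is admissible.

Each point of a tube stays within distance $2$ of its boundary. As the tubes are thin and $n\geq3$, a passage through a tube can be replaced by a detour on its boundary of at most twice the $g$-length. This gives the bound $2d_g+C$. At the end of the deformation the $O_j$ therefore have uniformly bounded diameter. This is the required upper bound.
\end{proof}

Finally we justify the choice of topology.

\begin{proposition}\label{prop:co}
If $M$ is noncompact, the set $\Rinv(M)$ with the compact-open topology is empty or weakly contractible.
\end{proposition}

\begin{proof}
Let $g$ be a family over $S^k$ in this space, and let $g_*\in\Rinv(M)$. Let $(\Lambda_j)$ be a compact exhaustion with $\Lambda_0=\emptyset$. We construct a path $h^s$, $s\geq0$, of families with invertible Dirac operator such that $h^0=g_*$ and $h^s=g$ on $\Lambda_j$ for $s\geq j$. Then $h^s\to g$, so $g$ is null-homotopic. For bounded $s$, the metric $h^s$ will equal $g_*$ outside a compact set.

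Given $h^j$, extend it over $[j,j+1]$ by interpolation with a cutoff, ignoring invertibility. The Dirac operators $D$ form a continuous family of Fredholm operators with a common domain. Take a ball $B\subset M\setminus\Lambda_{j+1}$. By unique continuation and compactness, there is a finite-dimensional graded submodule $E\subset C_c^\infty(B)$ whose orthogonal projection $P$ is injective on all the kernels. Then $(1-P)D$ maps onto $E^\perp$, and
\[L^s=\{(P\psi,D\psi)\mid D\psi\in E\}\]
is a continuous family of Lagrangians on $E$. The family $L^j$ is invertible.

By Lemma~\ref{lem:moves}, finitely many moves on $E$, trivial for $s=j$, carry $L^s$ to $L^j$. Applied to $D$, the same moves give a Fredholm Lagrangian with zero kernel, which is thus invertible. Each move can be approximated by a change of the metric in $B$ that is trivial for $s=j$. For $S_b$ this is Lemma~\ref{lem:shear}. The other two moves add a finite rank perturbation supported in $B$, so Proposition~\ref{prop:local} applies.
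\end{proof}

\appendix
\section{A quasi-isometry class without invertible Dirac operators}

\begin{proposition}\label{prop:ex}
There is a complete connected spin $3$-manifold $(M,g_0)$ with $\ind D^{g_0}=0$ in $KO_3(C^*(M,g_0))$ and $\Rinv(M,g_0)=\emptyset$.
\end{proposition}

\begin{proof}
For $k=11,19,27,\dots$ let $Z_k$ be the quotient by $\pm1$ of the round $k$-sphere of radius $k$. Attach $Z_k$ to the point $k$ of the ray $[0,\infty)$, at a point of $\mathbb{RP}^3\subset Z_k$. Call the resulting space $Z$.

In each $Z_k$ choose a finite $1$-dense set that contains a $1$-dense subset of $\mathbb{RP}^3$. Join all pairs of its points by edges that map to minimizing geodesics. Keep the copies of $\mathbb{RP}^3$, replace the other vertices by small spheres, and replace the edges and the ray by thin tubes. This gives a complete spin $3$-manifold $(M,g_0)$ with a continuous quasi-isometry $f\colon M\to Z$. By bordism invariance,
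\[f_*[M]=([\mathbb{RP}^3])_k\in KO_3^{lf}(Z)=\textstyle\prod_k\widetilde{KO}_3(Z_k).\]

\emph{The index vanishes.} By Poincar\'e duality $KO_3(Z_k)\cong KO^0(Z_k)$, and this group is generated by the two flat line bundles \cite{Ad}. So $f_*[M]$ is represented by a direct sum of Dirac operators on the $Z_k$, twisted by flat graded bundles. The scalar curvature of $Z_k$ is $1-\frac1k$. Hence this sum is invertible, and its coarse index is zero.

\emph{A secondary invariant.} Let $m=2^{(k-1)/2}$, and let $\mathcal T$ be the tautological line bundle of $Z_k$. Clifford multiplication by unit vectors between the half-spin representations of $\mathrm{Spin}(k+1)$ gives a unitary isomorphism $\mathcal T\otimes\mathbb C^m\cong\mathbb C^m$.

Given an odd Fredholm module over $C(Z_k)$, choose invertible compact perturbations of its operator and of the twist by $\mathcal T$. Identify their $m$-fold sums by this isomorphism, and take the spectral flow between them. Modulo $m$ it does not depend on the choices. It defines a homomorphism $K_1(Z_k)\to\ZZ/m$, cf.\ \cite{APS}.

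On $[\mathbb{RP}^3]$ we evaluate it by the Atiyah--Patodi--Singer formula. The local term vanishes, as $Z_k$ has no nonzero invariant $3$-form. The two spin structures of $\mathbb{RP}^3$ have reduced eta invariants $\pm\frac18$. So the value is $\pm m/4\neq0$.

\emph{No metric has a gap.} Suppose $g\in\Rinv(M,g_0)$. The map $M\to Z\to Z_k$ is constant outside a compact set. It lifts to an odd map $F$ from a double cover of $M$ to the sphere of radius $k$ in $\RR^{k+1}$. For large $k$ we have $|F(p)-F(q)|\leq Cd_g(p,q)+C$, with $C$ independent of $k$.

Replace each coordinate $F_i$ by $p\mapsto\inf_q(F_i(q)+Cd_g(p,q))$, then smooth and take the odd part. The resulting map $F'$ equals $F$ outside a compact set, and $|F'-F|$ and $|dF'|_g$ are $O(\sqrt k)$. So $F'/|F'|$ defines a map $M\to Z_k$ that is homotopic to the given one with compact support, and $|d(F'/|F'|)|_g=O(k^{-1/2})$.

Use this map to compute the invariant of $[M]$. Under the Clifford isomorphism, the $m$-fold sums of $D^g$ and of its twist by $\mathcal T$ differ by an endomorphism of norm $O(k^{-1/2})$. For large $k$ this is less than the spectral gap of $D^g$. So the spectral flow is zero, a contradiction.
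\end{proof}

\end{document}
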